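\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\vh}{\varphi}
\newcommand{\ze}{\zeta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title{On Sturm's oscillation theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

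\begin{document}

\begin{abstract}
We extend the Sturm--Hurwitz theorem to closed real analytic Riemannian manifolds of any dimension $n$.
The zero set of a real sum of Laplace eigenfunctions with frequencies between $\la$ and $\La$ has
$(n-1)$-dimensional measure at least $c\la^n/\La^{n-1}$, up to a power of $\log(e\La/\la)$,
whatever the coefficients are. Apart from the logarithm this is optimal.
We deduce versions in several variables of the oscillation theorems of Logan and of P\'olya and Wiener.
\end{abstract}

\maketitle

\section{Introduction}

This paper is devoted to the following estimate.

\begin{theorem} \label{main}
Let $M$ be a closed connected real analytic Riemannian manifold of dimension $n \ge 2$.
There is $c>0$ such that, for all $0<\la \le \La$ and all nonzero $f \in \cE(\la,\La)$,
\begin{equation} \label{eq:main}
  \cH^{n-1}(Z(f)) \ge c\, \frac{\la^n}{\La^{n-1}} \Big(\log \frac{e\La}{\la}\Big)^{-2n}.
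\end{equation}
\end{theorem}

(We write $Z(f)$ for the zero set of $f$ and $\cH^{n-1}$ for Hausdorff measure.
If $(e_j)$ is a real orthonormal basis of $L^2(M)$ with $\Delta e_j = -\la_j^2 e_j$ and $\la_j \ge 0$,
then $\cE(\la,\La)$ is the real span of those $e_j$ with $\la \le \la_j \le \La$.)

On the circle, a nonzero $f \in \cE(\la,\La)$ has at least $2\la$ and at most $2\La$ zeros.
This is the theorem of Sturm and Hurwitz; see \cite{BH} for its history.
The lack of a Sturm theory in higher dimensions was stressed by Arnold \cite{Arnold},
and Steinerberger \cite{St1,St2} proposed to build one on the measure of the zero set.
On analytic manifolds the upper bound is known: by Lin \cite{Lin} and Jerison and Lebeau \cite{JL},
\begin{equation} \label{eq:upper}
  \cH^{n-1}(Z(f)) \le C\La, \quad \text{ for all nonzero } f \in \cE(0,\La).
\end{equation}
For the lower bound, the results of \cite{St1,St2} were improved in \cite{CMO,CF}, which together give
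$\cH^{n-1}(Z(f)) \ge c\la\|f\|_1/\|f\|_\infty$ for smooth metrics and with no restriction on $\La$.
But the quotient of the norms can be of order $\la^{-n}$ already in $\cE(\la,2\la)$.
The resulting uniform bound $c\la^{1-n}$ tends to zero, whereas Theorem~\ref{main} gives $c\la$.

Lower bounds of the right order are known for a single eigenfunction \cite{DF,Logunov}
and, since recently, for harmonic functions \cite{Wang}.
Sums of eigenfunctions behave differently: an element of $\cE(\la,2\la)$ can be positive on a ball whose size is
independent of $\la$ \cite{KO}. Decio \cite{Decio} showed that this cannot happen if the number of terms is bounded,
and he pointed out that small nodal components are an obstacle to measure bounds even on surfaces.

Section~\ref{sec:proof} contains the proof of Theorem~\ref{main}, which rests on pluripotential theory.
The facts we need from that theory are collected in the appendix.
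In Section~\ref{sec:appl} we treat functions on $\R^n$ with a spectral gap and the zeros of iterated Laplacians.

For windows of bounded ratio, \eqref{eq:main} and \eqref{eq:upper} determine the exact order.
The case $\ka=1$ is the theorem of Donnelly and Fefferman \cite{DF}.

\begin{corollary}
For each $\ka \ge 1$ there is $C=C(M,\ka)$ such that
$C^{-1}\la \le \cH^{n-1}(Z(f)) \le C\la$ for all $\la>0$ and all nonzero $f \in \cE(\la,\ka\la)$.
\end{corollary}

The factor $\la^n/\La^{n-1}$ cannot be improved when $\La/\la$ is large either.
To see this, let $M=\TT^n := (\R/2\pi\mathbb Z)^n$, let $m$ be a large integer, and set
\[
  J(t) := 1+\Big(\frac{\sin(mt/2)}{\sin(t/2)}\Big)^4, \qquad
  F(x) := \Big(\sum_{j=1}^n (1-\cos x_j) - a\Big) \prod_{j=1}^n J(x_j),
\]
with $a>0$ chosen so that $\int F=0$. Since $\int J \ge cm^3$ and $\int (1-\cos t)J \le Cm$, we have $a \le Cm^{-2}$.
So $Z(F)$ bounds a convex set of diameter $O(1/m)$.
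For an integer $\la \ge 1$ and $\La := 2\sqrt n\, m\la$, the function $f(x) := F(\la x)$ lies in $\cE(\la,\La)$, and
$\cH^{n-1}(Z(f)) = \la\, \cH^{n-1}(Z(F)) \le C\la^n/\La^{n-1}$.
In particular, for $n\ge 2$ there is no lower bound in terms of $\la$ alone.
We do not know whether the logarithm in \eqref{eq:main} can be removed.

\section{Proof of Theorem \ref{main}} \label{sec:proof}

The core of the proof is an estimate for a trigonometric polynomial $g$ with a spectral gap.
Because of the gap, the regions where $g$ is positive and where it is negative are both norming sets for
polynomials of low degree with the weight $|g|$. Hence their weighted extremal functions are close, and so are their
equilibrium measures. This forces a large interface between the two regions.
That a sampling set constrains the equilibrium measure is a known principle, cf.\ \cite{BO}.
Here we need it in a quantitative form, for a weight whose degree exceeds that of the polynomials.

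\subsection*{Preparations}
The letters $c$ and $C$ stand for positive constants that may change from line to line.
Until the end of the proof of Proposition~\ref{prop:torus} they depend only on $n$.
The \emph{degree} of a trigonometric polynomial is the maximum of $|k|_\infty$ on its spectrum.
We use the two coordinate systems
\[
  z = x+iy \quad \text{ and } \quad \ze = (e^{iz_1},\dots,e^{iz_n}).
\]
So $\TT^n=\{y=0\}$ is a compact subset of $\ze$-space, and functions of $\ze$ are periodic functions of $z$.
For $d>0$ let $\cL_d$ be the set of plurisubharmonic (psh) functions $\psi \not\equiv -\infty$ of $\ze \in \CC^n$ with
$\psi \le d\log^+|\ze|+O(1)$.

Let $\psi \in \cL_d$, let $g \neq 0$ be a trigonometric polynomial of degree at most $\La$, and let $d \le \La$.
Then $U := \psi+\log|g|$ satisfies
\begin{equation} \label{eq:PL}
  U(x+iy) \le \max_{\TT^n} U + 2\La|y|_1,
\end{equation}
because $y \mapsto \max_x U(x+iy)$ is convex and at most $2\La|y|_1+O(1)$.

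For real $m \ge 1$, the nonnegative function $R_m := \sum_j \log(1+|\ze_j|^{2m})$ belongs to $\cL_{2nm}$.
Writing $|\ze_j|^{2m}=e^{-2my_j}$ we see that
\begin{equation} \label{eq:R}
  R_m \le C \quad \text{ and } \quad dd^c R_m \ge c\,m^2\, dd^c|z|^2 \quad \text{ on } \{|y|_\infty \le 1/m\}.
\end{equation}
On this set the Euclidean metrics in $z$ and in $\ze$ are comparable.

For an integer $\La \ge 1$, let $\cQ$ be the subdivision of $\TT^n$ into closed cubes of side $2\pi/\La$.
Every trigonometric polynomial $F$ of degree at most $2\La$ satisfies the Plancherel--P\'olya inequality
\begin{equation} \label{eq:PP}
  \Big(\frac{2\pi}{\La}\Big)^n \|F\|_\infty \le \sum_{Q \in \cQ} |Q| \sup_Q |F| \le C_1\|F\|_1.
\end{equation}
It follows from $F = F * \La^n\Theta(\La\,\cdot)$, where $\Theta$ is a Schwartz function with $\widehat\Theta=1$ on $[-2,2]^n$.

The first lemma is a version of the classical bounds for factors of polynomials.

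\begin{lemma} \label{lem:factor}
Let $1 \le m \le \La$ be integers. If $p$ and $g$ are trigonometric polynomials of degree at most $m$ and $\La$, respectively, then
\[
  \|p\|_\infty \|g\|_\infty \le (30\La/m)^{2nm}\, \|pg\|_\infty.
\]
\end{lemma}

\begin{proof}
After a translation, $|g|$ is maximal at $x=0$, that is, at $\ze=\mathbf 1 := (1,\dots,1)$.
The functions $p_1 := (\ze_1\cdots\ze_n)^m p$ and $g_1 := (\ze_1\cdots\ze_n)^\La g$ are polynomials of degree at most
$2m$ and $2\La$ in each $\ze_j$. Put $r := m/\La$, $p_2(w) := p_1(\mathbf 1+rw)$, and $g_2(w) := g_1(\mathbf 1+rw)$.
Let $\mathsf M$ denote the Mahler measure, i.e., the geometric mean of the modulus on $\{|w_1|=\dots=|w_n|=1\}$.

By \cite{Mahler}, the moduli of the coefficients of $p_2$ have sum at most $2^{2nm}\mathsf M(p_2)$.
Since $|w_j| \le 2/r$ if $|1+rw_j|=1$, we get $\|p\|_\infty \le (4/r)^{2nm}\mathsf M(p_2)$.
Moreover, $\|g\|_\infty=|g_2(0)| \le \mathsf M(g_2)$. Finally,
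\[
  \mathsf M(p_2)\mathsf M(g_2) = \mathsf M(p_2g_2) \le \sup_{|\ze|_\infty \le 1+r}|p_1g_1|
  \le (1+r)^{4n\La}\|pg\|_\infty \le e^{4nm}\|pg\|_\infty,
\]
and $4e^2<30$.
\end{proof}

The second lemma is Demailly's approximation argument \cite{Demailly}, carried out at the scale $1/d$.

\begin{lemma} \label{lem:OT}
There is an integer $C_2=C_2(n)\ge 1$ with the following property.
Let $d \ge 1$ be an integer, $\psi \in \cL_d$, and $a \in \TT^n$ with $\psi(a)>-\infty$.
Then there is a polynomial $h(\ze)$ of degree at most $C_2d$ such that
\[
  |h(a)|^2=e^{\psi(a)} \quad \text{ and } \quad
  \int_{|y|_\infty \le 1/d}\int_{\TT^n} |h|^2e^{-\psi}\,dx\,dy \le Cd^{-2n}.
\]
\end{lemma}

\begin{proof}
We work in the coordinates $\ze$. The ball $B := \{|\ze-a|<1/(2d)\}$ lies in $\{|y|_\infty \le 1/d\}$.
By (A5) there is a holomorphic $h_0$ on $B$ with $|h_0(a)|^2=e^{\psi(a)}$ and $\int_B|h_0|^2e^{-\psi} \le Cd^{-2n}$.
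Let $\theta \in C_c^\infty(B)$ be a rescaled standard cut-off function, with $0 \le \theta \le 1$ and $\theta=1$ on $\frac12B$.
The function $\tau := \theta\log(d^2|\ze-a|^2)$ is nonpositive, it satisfies $|\tau| \le C$ on $\supp\bar\p\theta$,
and $dd^c\tau \ge -Cd^2\,dd^c|\ze|^2$. By \eqref{eq:R}, if $A=A(n)$ is large, then
\[
  \Phi := \psi+n\tau+AR_d+\log(1+|\ze|^2)
\]
satisfies $dd^c\Phi \ge \gamma\, dd^c|\ze|^2$ for a continuous $\gamma>0$ with $\gamma \ge d^2$ on $\supp\theta$.
So (A6) provides a solution of $\bar\p w=h_0\bar\p\theta$ with
\[
  \int|w|^2e^{-\Phi} \le Cd^{-2}\int|h_0|^2|\bar\p\theta|^2e^{-\psi} \le Cd^{-2n}.
\]
Near $a$ the function $w$ is holomorphic and $e^{-\Phi}$ is not integrable. Hence $w(a)=0$.
Thus $h := \theta h_0-w$ is entire, $h(a)=h_0(a)$, and, since $\tau \le 0$,
\[
  \int_{\CC^n}|h|^2e^{-\psi-AR_d}(1+|\ze|^2)^{-1} \le Cd^{-2n}.
\]
It follows that $h$ is a polynomial of degree at most $(d+2nAd+2)/2$. The asserted bound follows from \eqref{eq:R}.
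\end{proof}

\subsection*{The estimate on the torus}
In order to pass to manifolds later, we must allow the sign of $g$ to be altered where $g$ is exponentially small.

\begin{proposition} \label{prop:torus}
There is $C_0=C_0(n)$ with the following property.
Let $1 \le N \le \La$ be integers, let $\ell := \log(e\La/N)$, and suppose that $N \ge C_0\ell^2$.
Let $g$ be a real trigonometric polynomial with spectrum in $\{N \le |k|_\infty \le \La\}$ and $\|g\|_\infty=1$.
If $u : \TT^n \to \R$ is continuous and $ug>0$ on $\{|g|>e^{-N}\}$, then
\[
  \cH^{n-1}(Z(u)) \ge c\,N^n\La^{1-n}\ell^{-2n}.
\]
\end{proposition}

The proof takes up this subsection. We may assume that $P := \cH^{n-1}(Z(u))$ is finite.

$\bullet$ We begin by fixing the parameters. Put $d := \lfloor \ep N/\ell\rfloor$ and $m := C_2d$, where $\ep' := C_2\ep<1$.
Then $m<N$. Since $t\log(30\La/t)$ increases for $0<t \le \La$, we have
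$m\log(30\La/m) \le \ep'N(2+\log(30/\ep'))$. So we can fix $\ep=\ep(n)>0$ such that
\begin{equation} \label{eq:par1}
  (30\La/m)^{2nm} \le e^{N/2}.
\end{equation}
The constant $C_0$ is chosen last, and no other constant depends on it.
Note that $\ell \ge 1$ and $\log\La \le \ell+\log N$. Thus, for large $C_0$,
\begin{equation} \label{eq:par2}
  d \ge \frac{\ep N}{2\ell} \ge \frac{\ep C_0\ell}{2} \ge 1, \qquad \log\frac{\La}{d} \le C\ell, \qquad C_1\La^ne^{-N/2} \le \frac18.
\end{equation}

$\bullet$ Let $\cQ_\pm$ be the set of all $Q \in \cQ$ with $|Q \cap \{\pm u>0\}| \ge |Q|/(8C_1)$, and let $K_\pm$ be the union of
these cubes. The spectral gap is used only in the next lemma.

\begin{lemma} \label{lem:norming}
For either sign, and for every trigonometric polynomial $p \ge 0$ of degree at most $m$,
\[
  \|pg\|_\infty \le 4C_1\sum_{Q \in \cQ_\pm}\sup_Q|pg|.
\]
In particular, $K_+$ and $K_-$ are not empty.
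\end{lemma}

\begin{proof}
By symmetry it is enough to treat the sign $+$. Let $F := pg$. Since $m<N$, we have $\int F=0$, and so the positive part $F_+$
has integral $\frac12\|F\|_1$. On $\{u \le 0\}$ we have $g \le e^{-N}$.
By Lemma~\ref{lem:factor}, \eqref{eq:par1}, \eqref{eq:PP}, and \eqref{eq:par2},
\[
  \int_{\{u \le 0\}}F_+ \le (2\pi)^ne^{-N}\|p\|_\infty \le (2\pi)^ne^{-N/2}\|F\|_\infty \le \tfrac18\|F\|_1.
\]
By \eqref{eq:PP}, the cubes outside $\cQ_+$ contribute at most $\frac18\|F\|_1$ to $\int_{\{u>0\}}F_+$. Therefore
$\frac14\|F\|_1 \le \sum_{Q \in \cQ_+}|Q|\sup_Q|F|$. Now apply \eqref{eq:PP} once more.
\end{proof}

$\bullet$ Next we pass from polynomials to psh functions.

\begin{lemma} \label{lem:nopeak}
There is $C_3=C_3(n)>0$ such that, for either sign, every $\psi \in \cL_d$ with $\psi+\log|g| \le 0$ on $K_\pm$ satisfies
$\psi+\log|g| \le C_3\ell$ on $\TT^n$.
\end{lemma}

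\begin{proof}
Let $U := \psi+\log|g|$ attain its maximum $t$ on $\TT^n$ at the point $a$. We may assume that $t>0$.
For $Q=I_1\times\dots\times I_n \in \cQ_\pm$, let $D_j$ be the $1/\La$-neighborhood of $I_j$ in the $z_j$-plane, and put
$\Omega_Q := D_1\times\dots\times D_n$. By \eqref{eq:PL}, $U \le t+2n$ on $\Omega_Q$, while $U \le 0$ on $Q$.
Let $\omega_j$ be continuous on $\overline{D_j}$, harmonic on $D_j\setminus I_j$, equal to $0$ on $I_j$, and equal to $1$ on $\p D_j$.
The maximum principle, applied in one variable after the other, gives
\[
  U(z) \le (t+2n)\sum_{j=1}^n\omega_j(z_j), \quad z \in \Omega_Q.
\]
Up to translation and scaling, $\omega_j$ is one fixed function. Hence $U \le t/2+n$ within distance $c/\La$ of $Q$, for some $c<1$.

Let $h$ be given by Lemma~\ref{lem:OT}. The function $|h^2g|$ is subharmonic and equals $|h|^2e^{-\psi}e^U$ almost everywhere. So
\[
  \sup_Q|h^2g| \le C\La^{2n}e^{t/2}\int_{\Omega_Q}|h|^2e^{-\psi}.
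\]
The sets $\Omega_Q$ have bounded overlap and lie in $\{|y|_\infty \le 1/d\}$.
The restriction of $|h|^2$ to $\TT^n$ is a nonnegative trigonometric polynomial of degree at most $m$.
Thus Lemma~\ref{lem:norming} yields
\[
  e^t=|h^2g|(a) \le C(\La/d)^{2n}e^{t/2},
\]
and $t \le C\ell$ by \eqref{eq:par2}.
\end{proof}

$\bullet$ Let $V_\pm$ be the upper semicontinuous regularization of
\[
  \sup\{\psi \in \cL_d : \psi+\log|g| \le 0 \text{ on } K_\pm\},
\]
and put $\mu_\pm := (dd^cV_\pm)^n$ and $\nu := \mu_+-\mu_-$.
Nonempty open subsets of $\TT^n$ are not pluripolar. So, by (A4), $V_\pm \in \cL_d$ is locally bounded and
\begin{equation} \label{eq:mu}
  \mu_\pm(\CC^n)=d^n, \qquad \supp\mu_\pm \subseteq K_\pm \cap \{V_\pm+\log|g| \ge 0\}.
\end{equation}
By Lemma~\ref{lem:nopeak}, if $\psi$ competes in one of the two suprema, then $\psi-C_3\ell$ competes in the other.
Together with \eqref{eq:PL}, the lemma gives
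\begin{equation} \label{eq:V}
  |V_+-V_-| \le C_3\ell, \qquad V_\pm+\log|g| \le C_3\ell+2\La|y|_1.
\end{equation}
These bounds imply that $\mu_+$ and $\mu_-$ are close in a weak sense.

\begin{lemma} \label{lem:weak}
Let $1/\La \le r \le 1$ and $S := \ell+\La r$. Let $B \subseteq \TT^n$ be a ball of radius $r$, and let
$\chi \in C^\infty(\TT^n)$ be real with $|\p^\al\chi| \le r^{-|\al|}$ for $|\al| \le 2$. Then
\begin{align}
  \Big|\int\chi\,d\nu\Big| &\le C\ell\,d^{n-1}/r, \label{eq:global} \\
  \mu_\pm(B) &\le CS^n, \label{eq:mass}
  \intertext{and, if $\supp\chi \subseteq B$,}
  \Big|\int\chi\,d\nu\Big| &\le C\ell\,S^{n-1}. \label{eq:local}
\end{align}
\end{lemma}

\begin{proof}
Put $\tilde\chi(z) := \chi(x)\theta(y/r)$, where $\theta$ is a fixed cut-off function supported in $\{|y|<1\}$ with $\theta(0)=1$.
We have $\nu=dd^c(V_+-V_-)\wedge T$ for the closed positive current
\[
  T := \sum_{j=0}^{n-1}(dd^cV_+)^j\wedge(dd^cV_-)^{n-1-j}.
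\]
By \eqref{eq:R}, $\pm dd^c\tilde\chi \le C\,dd^cR_{1/r}$. Hence, by \eqref{eq:V},
\[
  \Big|\int\chi\,d\nu\Big| = \Big|\int(V_+-V_-)\,dd^c\tilde\chi\wedge T\Big| \le C\ell\int dd^cR_{1/r}\wedge T.
\]
The function $\Psi := rR_{1/r}+(V_++V_-)/d$ is locally bounded, it belongs to $\cL_{2n+2}$, and
$(dd^c\Psi)^n \ge r\,d^{1-n}\,dd^cR_{1/r}\wedge T$. So \eqref{eq:global} follows from (A3).

For the other two bounds we work in $z$-space and regard $B$ as a ball in $\R^n$ with center $a$.
Let $\mathbb B_j$ be the open complex ball with center $a$ and radius $jr$.
We now assume that $\supp\chi \subseteq B$, so that $\supp\tilde\chi \subseteq \mathbb B_2$. Set
\[
  U := V_++V_-+2\log|g|, \qquad \vh := e^{U/S}, \qquad \be := r^{-2}dd^c|z-a|^2.
\]
By \eqref{eq:V}, the psh function $\vh$ satisfies $0 \le \vh \le C$ on $\mathbb B_4$.

For the moment, replace $V_+$, $V_-$, and $\log|g|$ by their convolutions with a radial mollifier of radius less than $r$,
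and define $T$, $U$, $\vh$ accordingly. We still have $|V_+-V_-| \le C_3\ell$ and $\vh \le C$ on $\mathbb B_3$. By (A2),
\begin{equation} \label{eq:CLN}
  \int_{\mathbb B_2}(\be+dd^c\vh)^n \le C.
\end{equation}
The identity $dd^c\vh=\vh\,(S^{-1}dd^cU+S^{-2}dU\wedge d^cU)$ shows that
\[
  \vh\,dd^cV_\pm \le \vh\,dd^cU \le S\,dd^c\vh \quad \text{ and } \quad d\vh\wedge d^c\vh \le \vh\,dd^c\vh.
\]
The first inequality gives
\begin{equation} \label{eq:T}
  \vh^n(dd^cV_\pm)^n \le S^n(dd^c\vh)^n, \qquad \vh^{n-1}T \le nS^{n-1}(dd^c\vh)^{n-1}.
\end{equation}
The second gives $0 \le dd^c(\vh^n) \le n^2\vh^{n-1}dd^c\vh$ and, on $\mathbb B_2$,
\[
  \pm(d\tilde\chi\wedge d^c\vh+d\vh\wedge d^c\tilde\chi) \le d\tilde\chi\wedge d^c\tilde\chi+d\vh\wedge d^c\vh \le C(\be+dd^c\vh).
\]
So $\pm dd^c(\tilde\chi\vh^n) \le C\vh^{n-1}(\be+dd^c\vh)$, by the product rule.
Integrating by parts and using \eqref{eq:CLN} and \eqref{eq:T}, we obtain
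\begin{align*}
  \Big|\int\tilde\chi\vh^n\big((dd^cV_+)^n-(dd^cV_-)^n\big)\Big|
  &= \Big|\int(V_+-V_-)\,dd^c(\tilde\chi\vh^n)\wedge T\Big| \le C\ell S^{n-1}, \\
  \int_{\mathbb B_2}\vh^n(dd^cV_\pm)^n &\le CS^n.
\end{align*}

As the radius of the mollifier decreases to $0$, the psh functions $\vh^n$ and $V_\pm$ decrease to the original ones.
By (A1), the latter satisfy
\[
  \Big|\int\chi\vh^n\,d\nu\Big| \le C\ell S^{n-1} \quad \text{ and } \quad \int_B\vh^n\,d\mu_\pm \le CS^n.
\]
On $\supp\mu_+\cup\supp\mu_-$ we have $|U| \le 2C_3\ell$, by \eqref{eq:mu} and \eqref{eq:V}.
Since $\ell \le S$, it follows that $\vh^n \ge c$ and $|\vh^n-1| \le C\ell/S$ there.
The first of these bounds yields \eqref{eq:mass}, and then the second yields \eqref{eq:local}.
\end{proof}

$\bullet$ To prove Proposition~\ref{prop:torus}, we test $\nu$ against regularizations of $\si := \sgn u$.
On a circle parallel to a coordinate axis, $\si$ is constant between zeros of $u$, and the number of these zeros, integrated over
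all parallel circles, is at most $CP$ \cite[2.10.25]{Federer}. Thus $\|\si(\cdot+\xi)-\si\|_1 \le CP|\xi|$ and
\begin{equation} \label{eq:BV}
  \int_{\TT^n}\int_{|\xi| \le r}|\si(x+\xi)-\si(x)|\,d\xi\,dx \le CPr^{n+1}, \quad r>0.
\end{equation}
Let $\eta \ge 0$ be smooth with integral $1$ and support in the unit ball. Put $\si_r := \si * r^{-n}\eta(\cdot/r)$ and $r_j := 2^j/\La$.

We start with the smallest scale $r_0$. Call $Q \in \cQ_+$ \emph{bad} if $\si_{r_0}<1/2$ at some point of $Q$.
Then $\{u<0\}$ has measure at least $c\La^{-n}$ within distance $r_0$ of that point, and $\{u>0\}$ has measure at least
$c\La^{-n}$ in $Q$. So the points $x \in Q$ contribute at least $c\La^{-2n}$ to \eqref{eq:BV} with $r=C/\La$.
Hence there are at most $CP\La^{n-1}$ bad cubes. Each has $\mu_+$-measure at most $C\ell^n$, by \eqref{eq:mass}.
In view of \eqref{eq:mu}, $\int\si_{r_0}\,d\mu_+ \ge d^n/2-C\ell^n\La^{n-1}P$.
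The same bound holds for $-\int\si_{r_0}\,d\mu_-$. Therefore
\begin{equation} \label{eq:small}
  \int\si_{r_0}\,d\nu \ge d^n-C\ell^n\La^{n-1}P.
\end{equation}

For the largest scale, let $A=A(n) \ge 2$ be large and let $J$ be minimal with $r_J \ge A\ell/d$.
By \eqref{eq:par2}, $J \le C\ell$, and $r_J \le 2A\ell/d \le 1$ if $C_0$ is large enough.
Since $|\p^\al\si_r| \le Cr^{-|\al|}$ for $|\al| \le 2$, \eqref{eq:global} shows that $A$ can be fixed so that
\begin{equation} \label{eq:large}
  \Big|\int\si_{r_J}\,d\nu\Big| \le \frac{d^n}{2}.
\end{equation}

Now let $r=r_j$ with $0 \le j<J$. Choose a partition of unity $(\chi_i)$ with $|\p^\al\chi_i| \le Cr^{-|\al|}$ for $|\al| \le 2$,
subordinate to balls $B_i$ of radius $r$ such that the balls $3B_i$ have bounded overlap.
The difference $\si_r-\si_{2r}$ does not change if we subtract from $\si$ its mean over $3B_i$. Thus, for $|\al| \le 2$,
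\[
  |\p^\al(\chi_i(\si_r-\si_{2r}))| \le Cr^{-|\al|}o_i, \quad \text{ where } \quad
  o_i := r^{-2n}\int_{3B_i}\int_{3B_i}|\si(x)-\si(x')|\,dx\,dx'.
\]
By \eqref{eq:BV}, $\sum_io_i \le CPr^{1-n}$. So \eqref{eq:local} gives
\[
  \Big|\int(\si_{r_j}-\si_{r_{j+1}})\,d\nu\Big| \le C\ell(\ell+2^j)^{n-1}r_j^{1-n}P = C\ell(1+2^{-j}\ell)^{n-1}\La^{n-1}P.
\]
Since $n \ge 2$, the sum over $j<J$ is at most $C\ell(J+\ell^{n-1})\La^{n-1}P \le C\ell^n\La^{n-1}P$.
Comparing with \eqref{eq:small} and \eqref{eq:large}, we find $d^n \le C\ell^n\La^{n-1}P$.
As $d \ge \ep N/(2\ell)$, Proposition~\ref{prop:torus} follows. \qed

\subsection*{Localization}
We reduce to the torus by means of Ehrenpreis' cut-off functions, with an order adapted to the frequency.
Let $I := [0,\pi]^n$ and let $x^*$ be its center.

\begin{lemma} \label{lem:loc}
For each $A \ge 1$ there are $C_*,c>0$, depending only on $n$ and $A$, with the following property.
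Let $D=\sum_{|\be| \le 2}a_\be\p^\be$, where $|\p^\al a_\be| \le A^{|\al|+1}\al!$ on $I$ for all $\al$.
Let $\ka \ge 1$ and let $q \ge C_*\log^2(e\ka)$ be an integer.
Suppose that $F \in C^\infty(I)$ is real, $|F(x^*)| \ge 1$, and
\begin{enumerate}
  \item[(a)] $|\p^\al F| \le e^{2q}(\ka q)^{|\al|}$ for $|\al| \le 2q$,
  \item[(b)] $F=D^qH$ for some $H \in C^\infty(I)$ with $\|H\|_{L^1(I)} \le (C_*q)^{-2q}$.
\end{enumerate}
Then every continuous $u : I \to \R$ with $|u-F| \le e^{-2q}$ satisfies
\[
  \cH^{n-1}(Z(u)) \ge c\,q\,\ka^{1-n}(\log e\ka)^{-2n}.
\]
\end{lemma}

\begin{proof}
By \cite[Theorem 1.4.2]{HormanderI} there is a smooth $\chi$ with support in the interior of $I$ such that
$0 \le \chi \le 1$, $\chi(x^*)=1$, and $|\p^\al\chi| \le (Cq)^{|\al|}$ for $|\al| \le 2q$.
We regard $v := \chi F$ as a function on $\TT^n$ and estimate its Fourier coefficients.

Let $B \ge 4A$ and $2 \le j \le 2q$, and suppose that $|\p^\al\psi| \le b(Bq)^{|\al|}$ for $|\al| \le j$.
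Since $\binom{\al}{\gamma}\gamma! \le (2q)^{|\gamma|}$, the Leibniz rule gives
\[
  |\p^\al(a_\be\psi)| \le Ab(Bq)^{|\al|}\sum_\gamma(2A/B)^{|\gamma|} \le 2^nAb(Bq)^{|\al|}, \quad |\al| \le j.
\]
So, if $D^t$ is the transpose of $D$, then $D^t\psi$ satisfies the same hypothesis with $j-2$ and $C(Bq)^2b$ in place of $j$ and $b$.
For $|k|_\infty<q$ we may start with $\psi=\chi e^{-ik\cdot x}$, $j=2q$, $b=1$, and $B=B(n,A)$.
After $q$ steps we get $|(D^t)^q\psi| \le (Cq)^{2q}$.
By (b) and integration by parts, $|\hat v(k)| \le e^{-4q}$ if $C_*$ is large.

By (a), $|\p_i^{2q}v| \le (C\ka q)^{2q}$ for all $i$. Hence there is an integer $\La$ with $\ka q \le \La \le C\ka q$ such that
$|\hat v(k)| \le e^{-4q}(\La/|k|_\infty)^{2q}$ for $k \ne 0$.
Let $g$ be the part of the Fourier series of $v$ with $q \le |k|_\infty \le \La$. It is real, and for large $C_*$,
\[
  \|v-g\|_\infty \le C\La^ne^{-4q} \le e^{-2q}.
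\]

Extend $u$ to a continuous function on $\TT^n$ which is even in each variable.
This multiplies the measure of its zero set by at most $2^n$.
We have $\|g\|_\infty \ge 1/2$ and $|\chi u-g| \le 2e^{-2q} \le e^{-q}\|g\|_\infty$.
So $ug>0$ wherever $|g|>e^{-q}\|g\|_\infty$.
If $C_*$ is large, then Proposition~\ref{prop:torus} applies to $g/\|g\|_\infty$ with $N=q$.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
From now on the constants may depend on $M$.
Fix finitely many analytic charts in which the metric is uniformly positive and satisfies uniform analytic bounds,
and such that each point of $M$ is the center of a coordinate cube of fixed size in one of them.

We need a Bernstein inequality for $f=\sum c_je_j \in \cE(\la,\La)$. As in \cite{Lin,JL}, consider the harmonic function
$W(x,t) := \sum c_j\cosh(\la_jt)e_j(x)$ on $M\times\R$. Its $L^2$-norm on $M\times[-\rho,\rho]$ is at most
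$\sqrt{2\rho}\,e^{\La\rho}\|f\|_2$. By interior analytic regularity \cite{MN} and scaling, at the center of a
coordinate ball $B$ of radius $\rho \le \rho_0(M)$ we have
$|\p^\al W| \le C(C|\al|/\rho)^{|\al|}\rho^{-(n+1)/2}\|W\|_{L^2(B)}$.
After shrinking the coordinate cubes, we therefore have on each of them
\begin{equation} \label{eq:Bernstein}
  |\p^\al f| \le C\rho^{-n/2}e^{\La\rho}\Big(\frac{C|\al|}{\rho}\Big)^{|\al|}\|f\|_2, \quad 0<\rho \le \rho_0.
\end{equation}

$\bullet$ We first prove a version of the theorem which is stable under small perturbations.

\begin{proposition} \label{prop:stable}
There is $C_4=C_4(M)$ with the following property.
Let $0<L \le \la \le \La$ with $L \ge C_4\log^2(e\La/L)$, and let $f \in \cE(\la,\La)$ be nonzero.
If $u : M \to \R$ is continuous and $\|u-f\|_\infty \le e^{-L}\|f\|_\infty$, then
\[
  \cH^{n-1}(Z(u)) \ge c\,\frac{L^n}{\La^{n-1}}\Big(\log\frac{e\La}{\la}\Big)^{-2n}.
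\]
\end{proposition}

\begin{proof}
Normalize $f$ so that $\|f\|_\infty=|f(x_0)|=1$. Then $\|f\|_2 \le C$.
Put $r := c_0L/\la$, where $c_0=c_0(M) \le 1$ is so small that $\iota(x) := x_0+r(x-x^*)$ maps $I$ into the coordinate cube at $x_0$.
The pull-back $D$ of $r^2\Delta$ by $\iota$ is as in Lemma~\ref{lem:loc}, with $A=A(M)$. Let $C_*$ be the corresponding constant, and set
\[
  q := \lfloor\delta L\rfloor, \quad \text{ where } \quad \delta := \min\{1/2,\ \rho_0,\ c_0/(eC_*)\}.
\]
For large $C_4$ we have $q \ge \delta L/2$. Let $F := f\circ\iota$ and $H := r^{-2q}(\Delta^{-q}f)\circ\iota$, where $\Delta$ is
inverted on $\cE(\la,\La)$. Then $F=D^qH$. Since $\|\Delta^{-q}f\|_2 \le C\la^{-2q}$ and $r\la \ge eC_*q$,
\[
  \|H\|_{L^1(I)} \le Cr^{-n/2}(r\la)^{-2q} \le Cr^{-n/2}e^{-2q}(C_*q)^{-2q}.
\]
Moreover, \eqref{eq:Bernstein} with $\rho := q/\La$ gives
\[
  |\p^\al F| \le C\rho^{-n/2}e^q(Cr\La)^{|\al|} \le C\rho^{-n/2}e^q(\ka q)^{|\al|}, \quad |\al| \le 2q,
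\]
where $\ka := C'\La/\la$ and $C'=C'(M) \ge 1$.
The numbers $1/r$, $1/\rho$, and $\ka$ are at most $C\La/L$. So, if $C_4$ is large, then (a) and (b) hold and
$q \ge C_*\log^2(e\ka)$. Also $|u\circ\iota-F| \le e^{-L} \le e^{-2q}$. Lemma~\ref{lem:loc} yields
\[
  \cH^{n-1}(Z(u)) \ge c\,r^{n-1}q\,\ka^{1-n}(\log e\ka)^{-2n},
\]
which is the assertion.
\end{proof}

$\bullet$ If $\la \ge C_4\log^2(e\La/\la)$, then \eqref{eq:main} is the case $L=\la$, $u=f$ of Proposition~\ref{prop:stable}.
Otherwise it suffices to show that $\cH^{n-1}(Z(f)) \ge c\La^{1-n}$.
Since $f \ne 0$, the number $\La$ is at least the smallest positive $\la_j$.
So \eqref{eq:Bernstein} with $\al=0$ and $\rho=c/\La$ gives
\[
  \|f\|_\infty^2 \le C\La^n\|f\|_2^2 \le C\La^n\|f\|_1\|f\|_\infty.
\]
As $\int f=0$, both $\{f>0\}$ and $\{f<0\}$ have volume at least $c\La^{-n}$.
The isoperimetric inequality on $M$ now gives $\cH^{n-1}(Z(f)) \ge c\La^{1-n}$.
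This proves Theorem~\ref{main}. \qed

\section{Spectral gaps and iterated Laplacians} \label{sec:appl}

Two classical relatives of the Sturm--Hurwitz theorem extend to several variables by the same method.

Logan \cite{Logan} proved that the sign changes of a nonzero bounded real function on $\R$, whose spectrum is bounded and
omits $(-\la,\la)$, have lower density at least $\la/\pi$.
Eremenko and Novikov \cite{EN} removed the assumption that the spectrum is bounded.
For $n \ge 2$, the periodic examples in the introduction show that the outer radius of the spectrum must enter the estimate,
and that the next theorem is optimal up to the logarithm.

\begin{theorem}
Let $n \ge 2$ and $0<\la \le \La$. Let $f : \R^n \to \R$ be bounded, continuous, and not identically zero, and suppose that
$\supp\hat f \subseteq \{\la \le |\xi| \le \La\}$. Then, with $c=c(n)>0$,
\[
  \liminf_{R \to \infty}\frac{\cH^{n-1}(Z(f)\cap B(0,R))}{R^n} \ge c\,\frac{\la^n}{\La^{n-1}}\Big(\log\frac{e\La}{\la}\Big)^{-2n}.
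\]
\end{theorem}

\begin{proof}
We may assume that $\|f\|_\infty \le 2$ and $|f(x_0)| \ge 1$ for some $x_0$.
By Bernstein's inequality, $|\p^\al f| \le 2\La^{|\al|}$.
A smooth function which equals $-|\xi|^{-2}$ for $|\xi| \ge 1/2$ is the Fourier transform of an integrable kernel.
Rescaling this kernel and convolving $q$ times, we find $f_q$ with $\Delta^qf_q=f$ and $\|f_q\|_\infty \le 2(C/\la)^{2q}$.

Let $r := C'q/\la$ with $C'=C'(n)$ large, and let $\iota(x) := x_0+r(x-x^*)$.
For all large $q$, Lemma~\ref{lem:loc} applies with $D=\Delta$, $u=F=f\circ\iota$, $H=r^{-2q}f_q\circ\iota$, and $\ka=C'\La/\la$. It gives
\[
  \cH^{n-1}(Z(f)\cap\iota(I)) \ge c\,r^n\la^n\La^{1-n}(\log(e\La/\la))^{-2n}.
\]
Given a large $R$, take the largest $q$ with $\iota(I) \subseteq B(0,R)$. Then $r \ge cR$.
\end{proof}

P\'olya and Wiener \cite{PW} showed that a smooth periodic function is a trigonometric polynomial if the number of sign changes
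of its $k$-th derivative in a period stays bounded. Hille \cite{Hille} obtained analogues for iterates of Sturm--Liouville operators.
The stability in Proposition~\ref{prop:stable} leads to a version on $M$.
We make no claim that the restriction on the Gevrey order is optimal.

\begin{theorem}
Let $M$ be as in Theorem~\ref{main}, and let $f : M \to \R$ be a nonconstant function of Gevrey class $G^s$,
where $1 \le s<n/(n-1)$. The following two statements are equivalent:
\begin{enumerate}
  \item[(a)] $\sup_k\cH^{n-1}(Z(\Delta^kf))<\infty$.
  \item[(b)] $f$ is a finite sum of eigenfunctions.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:upper}, (b) implies (a). Suppose that (b) fails.
The sequence $a_k := \|\Delta^kf\|_2$ is log-convex, by the Cauchy--Schwarz inequality, and $a_k^{1/k} \to \infty$.
So $b_k := (a_{k+1}/a_k)^{1/2}$ increases to infinity.
Since $f$ is of class $G^s$ and $\Delta$ has analytic coefficients, $a_k \le C^{k+1}k^{2sk}$; this follows from the Leibniz rule
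as in Lemma~\ref{lem:loc}. Choose an integer $p \ge 2$ such that $s' := sp/(p-1)<n/(n-1)$.
From $b_k^{2(p-1)k} \le a_{pk}/a_k$ we get $b_k \le Ck^{s'}$ for $k \ge 1$.
As $s'<2$, there are infinitely many $k$ with $b_{3k} \le 9b_k$. We consider only large $k$ of this kind.

Put $\la := b_k/e$ and $\La := 9eb_k$. Decompose $u := \Delta^{2k}f=u_0+u_1+u_2$ according to whether the frequencies lie
below, in, or above $[\la,\La]$. Since $a_{2k} \ge b_k^{2k}a_k$ and $a_{3k} \le (9b_k)^{2k}a_{2k}$,
\[
  \|u_0\|_2 \le \la^{2k}a_k \le e^{-2k}a_{2k}, \qquad
  \|\Delta^nu_2\|_2 \le \La^{2n-2k}a_{3k} \le \La^{2n}e^{-2k}a_{2k}.
\]
By the Sobolev inequality, $\|u-u_1\|_\infty \le C\La^{2n}e^{-2k}a_{2k}$.
Because $\La \le Ck^2$ and $\|u\|_\infty \ge c\,a_{2k}$, we conclude that $\|u-u_1\|_\infty \le e^{-k}\|u_1\|_\infty$.

Let $L := \min\{k,\la\}$. Then $L \to \infty$ and $\La/L \le CL$, so that Proposition~\ref{prop:stable} applies to $u_1$ and $u$. It gives
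\[
  \cH^{n-1}(Z(\Delta^{2k}f)) \ge c\,L^nb_k^{1-n} \ge c\min\{b_k,\ k^{n-(n-1)s'}\}.
\]
The right-hand side tends to infinity. Thus (a) fails.
\end{proof}

\appendix

\section{Plurisubharmonic functions}

We normalize $dd^c=\frac{i}{\pi}\p\bar\p$. For locally bounded psh functions, the Bedford--Taylor product
$dd^cv_1\wedge\dots\wedge dd^cv_j$ is a closed positive current, and it is symmetric and additive in its arguments.
The first three facts can be found in \cite{BT} and \cite[Chapters 3 and 5]{Klimek}.
\begin{enumerate}
  \item[(A1)] If psh functions $v_0^{(k)},\dots,v_n^{(k)}$ decrease to locally bounded psh functions $v_0,\dots,v_n$, then
  $v_0^{(k)}dd^cv_1^{(k)}\wedge\dots\wedge dd^cv_n^{(k)}$ converges weakly to $v_0\,dd^cv_1\wedge\dots\wedge dd^cv_n$.

  \item[(A2)] (Chern--Levine--Nirenberg) If $v$ is psh and $|v| \le 1$ on a ball of radius $3r$ in $\CC^n$, then $(dd^cv)^n$ has mass
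  at most $C(n)$ on the concentric ball of radius $2r$.

  \item[(A3)] If $v \in \cL_d$ is locally bounded, then $\int_{\CC^n}(dd^cv)^n \le d^n$.

  \item[(A4)] (See \cite{Bloom}.) Let $K \subseteq \CC^n$ be compact, and let $w \ge 0$ be continuous on $K$ with $\{w>0\}$ not pluripolar.
  Let $V$ be the upper semicontinuous regularization of $\sup\{\psi \in \cL_d : \psi+\log w \le 0 \text{ on } K\}$.
  Then $V \in \cL_d$ is locally bounded, $(dd^cV)^n$ has mass $d^n$, and its support lies in $\{\ze \in K : V+\log w \ge 0\}$.

  \item[(A5)] (Ohsawa--Takegoshi \cite{OT}) If $\psi$ is psh on the ball $B=B(a,r) \subseteq \CC^n$ and $\psi(a)>-\infty$, then there is a
  holomorphic $h$ on $B$ with $|h(a)|^2=e^{\psi(a)}$ and $\int_B|h|^2e^{-\psi} \le C(n)r^{2n}$.

  \item[(A6)] (H\"ormander \cite[Theorem $2.2.1'$]{Hormander65}) Let $\Phi$ be psh on $\CC^n$ with $dd^c\Phi \ge \gamma\,dd^c|\ze|^2$, where
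  $\gamma>0$ is continuous. For every $\bar\p$-closed $(0,1)$-form $\al$ there is $w$ with $\bar\p w=\al$ and
  $\int|w|^2e^{-\Phi} \le C(n)\int|\al|^2\gamma^{-1}e^{-\Phi}$, provided that the right-hand side is finite.
\end{enumerate}

\end{document}
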